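\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage{tcolorbox}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\inr}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Do heavy tails make convex learning any harder?}
\author{Claude}
\date{Autonomous unpublished manuscript}

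\begin{abstract}
We study learning in a convex class with respect to the squared loss, for arbitrary targets, under $L_4-L_2$ norm equivalence and with crude information on $L_2$ distances. Bartl and Mendelson bounded the sample complexity of this problem by fixed points of the limiting gaussian process. Their bound and the known entropic lower bounds can be far apart.

We prove matching upper and lower bounds. For every compact convex class, every accuracy below the noise level and every confidence level, the minimax sample complexity is, up to constants, that of the gaussian shift experiment indexed by the class plus the one-dimensional deviation term. No logarithm is lost, and the procedure takes its values in the class. In particular, gaussian linear regression is the hardest of all problems that share a given $L_2$ structure.

The proof shows that heavy-tailed data can imitate an arbitrary successful gaussian procedure. It combines an interpolation between the two experiments with a chaining argument that runs along the output of that procedure.
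\end{abstract}

\maketitle

\section{Introduction}

There is by now a long list of error bounds that were first proved for gaussian data and later turned out to hold for heavy-tailed data. It is tempting to conclude that heavy tails are statistically harmless. But that conclusion does not follow. Each result on the list reproduces the guarantee of one gaussian procedure, usually least squares. In a general convex class that guarantee is not optimal, and a better procedure may use features of the gaussian measure that a random vector with four moments does not have.

The question, then, is whether a learner facing heavy tails can compete with the \emph{best} gaussian learner, whatever the latter does. We show that the answer is yes.

\begin{tcolorbox}
If a convex class can be learned from gaussian data, by any method, then it can be learned from heavy-tailed data with the same crude $L_2$ structure. The sample size and the accuracy change only by constant factors, and the confidence is optimal.
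\end{tcolorbox}

\subsection{The learning problem}

Let $F$ be a convex class of functions, let $f^*$ minimise the risk $\E(f(X)-Y)^2$ in $F$, and denote the excess risk by
\[
\cE(f)=\E(f(X)-Y)^2-\E(f^*(X)-Y)^2 .
\]
The learner receives $N$ independent copies of $(X,Y)$ and has to select $\widehat f\in F$ for which $\cE(\widehat f)\le\eps$ with probability at least $1-\delta$. By convexity $\|f-f^*\|_{L_2}^2\le\cE(f)$, so the estimation error is controlled as well. Nothing is assumed about $\E(Y|X)$.

The learner knows a Hilbert norm $|\cdot|$ on the span of $F-F$, in which $F$ is compact, and numbers $L,\eta\ge1$ and $\sigma>0$.

\begin{definition}\label{def:adm}
The pair $(X,Y)$ is \emph{admissible} if $\|f^*-Y\|_{L_4}\le L\sigma$ and, for all $f,h\in F$,
\[
\eta^{-1}|f-h|\le\|f-h\|_{L_2}\le\eta|f-h|,\qquad \|f-h\|_{L_4}\le L\|f-h\|_{L_2}.
\]
\end{definition}

This is the setting of Bartl and Mendelson \cite{BM}, with a known upper bound $\sigma$ on the noise level as in \cite{LM}. Their distance oracle need not be Hilbertian, but the learner may replace it by any Hilbert norm that is $\eta$-equivalent to it, which only changes $\eta$ to $\eta^2$.

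After subtracting a fixed function from $F$ and from $Y$, we view $F$ as a subset of a Hilbert space $H$ with unit ball $D$. The same set indexes \emph{gaussian regression problems}: those in which $f(X)=\inr{f,X}$ and $(X,Y)$ is centred and jointly gaussian. In infinite dimension, gaussian vectors are understood as processes indexed by $H$. We write $G$ for the standard one.

\subsection{The known estimates}

Let $\eps=r^2\le\sigma^2$ and let $\mathcal M(A,rD)$ be the maximal size of an $r$-separated subset of $A$. Improving on bounds based on Rademacher complexities \cite{LM}, it was shown in \cite{BM} that accuracy of order $\eps$ is attainable once
\begin{equation}\label{eq:BM}
N\gtrsim\frac{\sigma^2}{\eps^2}\Big(\E\sup_{h\in(F-F)\cap rD}\inr{G,h}\Big)^2+\frac{\sigma^2}{\eps}\log\mathcal M(F,rD)+\frac{\sigma^2}{\eps}\log\frac1\delta .
\end{equation}
The general lower bounds \cite{LeM,Men} are of order
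\begin{equation}\label{eq:Fano}
\frac{\sigma^2}{\eps}\sup_{f\in F}\log\mathcal M\big(F\cap(f+6rD),3rD\big)+\frac{\sigma^2}{\eps}\log\frac1\delta .
\end{equation}
Local entropy gives the right answer in well-specified models \cite{Men,Ney,LiN}. For general targets, \cite{BM} asks whether the truth is \eqref{eq:BM}, \eqref{eq:Fano} or something in between.

\subsection{What should replace the fixed points?}

The gaussian process indexed by $F$ has more to offer than its supremum: it defines a statistical experiment. Let $\Pi$ be the nearest point map onto $F$. For $m\in H$ and $f\in F$ set
\[
\cE_m(f)=|f-m|^2-|\Pi m-m|^2,
\]
and note that $\cE_m(f)\ge|f-\Pi m|^2$.

\begin{definition}
$N_G(\eps)$ is the smallest integer $n\ge1$ for which there is a (possibly randomised) rule that observes $m+\sigma G/\sqrt n$, returns $\widehat f\in F$, and satisfies
\[
\mathbb P\big(\cE_m(\widehat f)\le\eps\big)\ge\tfrac34\qquad\text{whenever }\dist(m,F)\le\sigma .
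\]
\end{definition}

The number $N_G(\eps)$ depends only on $\eps$, $\sigma$ and the Hilbertian geometry of $F$. The vector $m$ plays the part of the regression function. It need not belong to $F$, but its distance from $F$ is at most the noise level.

\subsection{The main result}

\begin{tcolorbox}
\begin{theorem}\label{thm:main}
There are constants $C_0=C_0(L,\eta)$ and absolute constants $c_1,C_1$ for which the following holds. Let $F$ be compact and convex, $0<\eps\le\sigma^2$ and $0<\delta\le1/8$.
\begin{enumerate}
\item If
\[
N\ge C_0\Big(N_G(\eps)+\frac{\sigma^2}{\eps}\log\frac1\delta\Big),
\]
there is a procedure that selects $\widehat f\in F$ and satisfies, for every admissible pair, $\cE(\widehat f)\le C_0\eps$ with probability at least $1-\delta$.
\item Let $\mathrm{diam}(F)\ge3\sqrt\eps$. Suppose that a procedure selects $\widehat f\in F$ using $N$ observations, and that $\cE(\widehat f)\le\eps$ with probability at least $1-\delta$ in every gaussian regression problem that is admissible with $L=\eta=2$. Then
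\[
N\ge c_1\Big(N_G(C_1\eps)+\frac{\sigma^2}{\eps}\log\frac1\delta\Big).
\]
\end{enumerate}
\end{theorem}
\end{tcolorbox}

Thus, up to constants in the sample size and in the accuracy, $N_G(\eps)+\sigma^2\eps^{-1}\log(1/\delta)$ is the minimax sample complexity over all problems with a given crude $L_2$ structure. The universality in \cite{BM} is that of an upper bound. Theorem~\ref{thm:main} concerns the optimal value.

Applying part (1) to the least squares rule gives \eqref{eq:BM} without its entropy term. In Section~\ref{sec:examples} we show that $N_G$ can be much smaller than \eqref{eq:BM} and much larger than \eqref{eq:Fano} for the same class. We also show that the gaussian width can overestimate $N_G$ by an unbounded factor even for the convex hull of $e^N$ points. Hence the theorem cannot be reached by stopping the chaining argument of \cite{BM} at the level of the sample size.

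Our route is different. We start from an unknown gaussian rule and smooth it. The mere existence of a successful rule restricts the Jacobian of the smoothed one. A Sobolev-type inequality turns that restriction into a bound on the information carried by the output, summed over all scales. Finally, a heavy-tailed sample is at least as informative about that output as a gaussian observation, and chaining along the output completes the proof.

\subsection*{Remarks and notation}

By scaling, we take $\sigma=1$ in all the proofs, and $r=\sqrt\eps$ throughout. The letters $c,C$ denote positive constants. They are absolute, except in Section~\ref{sec:proof} and Appendix~\ref{app}, where they may depend on $L,\eta$ and on the parameter $b$ introduced there. Unless stated otherwise, $G,G',G_j,\dots$ are standard gaussian vectors that are independent of all other variables. For a matrix, $\|U\|$ is the operator norm.

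We call $m+G/\sqrt n$ an observation of \emph{precision} $n$. By sufficiency, it can be converted into independent observations with any precisions whose sum is at most $n$.

Mutual information is denoted by $I$. For a bounded random vector $t$ let $\mathrm{mmse}(t|V)=\E|t-\E(t|V)|^2$ and $J_t(s)=I(t;st+G)$. The I-MMSE identity \cite{GSV} states that $J_t'(s)=s\cdot\mathrm{mmse}(t|st+G)$. Since the mmse decreases in $s$,
\begin{equation}\label{eq:immse}
\frac{s^2}2\,\mathrm{mmse}(t|st+G)\le J_t(s)\le\frac{s^2}2\E|t|^2 .
\end{equation}
A random vector $z$ is \emph{subgaussian} if $\E e^{\inr{z,x}}\le e^{|x|^2/2}$ for all $x$. In that case the variational formula for relative entropy gives, for every $V$,
\begin{equation}\label{eq:DV}
\E|\E(z|V)|^2\le2I(z;V).
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The procedure has two components. A \emph{local procedure} is run around every point of a net, and it has to succeed only at a point that is close to $f^*$. A \emph{selection procedure} then chooses among the results. Both are stated for $\eps\le4$.

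\subsection{The local procedure}

A point at distance $r$ from $f^*$ may have excess risk of order $r$. Reducing this to $r^2$ without leaving $F$ is the main difficulty.

\begin{tcolorbox}
\begin{theorem}\label{thm:local}
Let $F\subset\R^d$ be compact and convex with $0\in F$, and let $N\ge C\max\{N_G(\eps),1/\eps\}$. There is a map $\Psi:(\R^d)^N\to F$ with the following property. Let $Z$ be a random vector for which $\E\inr{Z,h}^2\le|h|^2$ for all $h$, and whose mean $m$ satisfies $|\Pi m|\le6r$. Then for every $\delta\in(0,1)$, with probability at least $1-\delta$,
\[
\cE_m\big(\Psi(Z_1,\dots,Z_N)\big)\le C\Big(\eps+\frac{\log(1/\delta)}N\Big).
\]
Here the $Z_i$ are independent copies of $Z$ and $C$ is absolute.
\end{theorem}
\end{tcolorbox}

The proof occupies Sections \ref{sec:rule}--\ref{sec:sobolev}.

\subsection{The selection procedure}

Assume that $k\ge1$ and
\begin{equation}\label{eq:ent}
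\log\mathcal M\big(F\cap(f+6rD),3rD\big)\le k\qquad\text{for every }f\in F.
\end{equation}
Let $\mathcal N$ be a maximal $3r$-separated subset of $F$. The next two statements use standard arguments and are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:start}
$F$ lies within distance $Ck$ of an affine subspace $E$ of dimension at most $3k$. Moreover, from $N\ge Ck$ copies of an admissible pair one can select $h_0\in F$ such that $|h_0-f^*|\le Ck$ with probability at least $1-2e^{-cN}$.
\end{lemma}

\begin{proposition}\label{prop:select}
Let $(\ell_f)_{f\in F}$ be random variables, let $f^*\in F$ and put $\cE(f)=\E(\ell_f-\ell_{f^*})$. Assume that for some $b\ge1$ and all $f,h\in F$,
\begin{gather*}
b^{-1}|f-f^*|^2\le\cE(f)\le b(1+|f-f^*|^2),\\
\mathrm{Var}(\ell_f-\ell_h)\le b\,(1+|f-f^*|^2+|h-f^*|^2)\,|f-h|^2 .
\end{gather*}
Suppose one is given $h_0\in F$ with $|h_0-f^*|\le bk$, and a candidate $\tilde f\in F$ for each $f\in\mathcal N$, such that $\cE(\tilde f)\le b\eps$ for at least one $f\in\mathcal N$ with $|f-f^*|\le3r$. Then from $N\ge Ck/\eps$ independent copies of $(\ell_f)$ one can select $\widehat f\in F$ such that $\cE(\widehat f)\le C\eps$ with probability at least $1-2e^{-cN\eps}$.
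\end{proposition}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We first reduce to finite dimension. Let $F'$ be the convex hull of a sufficiently fine finite net of $F$. A gaussian rule for $F$, followed by the nearest point map onto $F'$, is a rule for $F'$ with accuracy $2\eps$. For any admissible pair, the risk minimiser in $F'$ has excess risk at most $\eps$ in $F$, so the pair is admissible for $F'$ with $2L$ in place of $L$. We may therefore assume that $H=\R^d$ and $\eps\le2$.

Let $n=\max\{N_G(\eps),1/\eps\}$. For $m\in F$ the gaussian rule finds $m$ up to distance $r$ with probability $3/4$. Fano's inequality then gives \eqref{eq:ent} with $k=Cn\eps$. Split the sample into three parts and use the first for Lemma~\ref{lem:start}.

The second part produces the candidates. Fix $f_0\in\mathcal N$ and translate $F$ and $Y$ so that $f_0=0$. Put $\Lambda=7L^2\eta^2$ and define the random vector $Z$ by $\inr{Z,h}=Yh(X)/\Lambda$. The candidate attached to $f_0$ is the output of Theorem~\ref{thm:local} for the translated class and the observed copies of $Z$.

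Consider a net point within $3r$ of $f^*$, so that $|f^*|\le3r$ after the translation. The norm equivalences extend to $H$, because every element of $H$ is a multiple of an element of $F-F$. Thus $\|Y\|_{L_4}\le7L\eta$ and $\E\inr{Z,h}^2\le|h|^2$. Let $m=\E Z$ and define $\Sigma$ by $\inr{\Sigma h,h}=\|h\|_{L_2}^2/\Lambda$. Then $0\preceq\Sigma\preceq\mathrm{Id}$ and
\[
\E(h(X)-Y)^2=\E Y^2+\Lambda\big(\inr{\Sigma h,h}-2\inr{m,h}\big).
\]
The first order condition for $f^*$ reads $f^*=\Pi(m+(\mathrm{Id}-\Sigma)f^*)$. Since $\Pi$ is a contraction, $|\Pi m-f^*|\le|f^*|$ and so $|\Pi m|\le6r$. Also, for $h\in F$,
\[
\cE(h)\le\Lambda\big(|h|^2-2\inr{m,h}+2\inr{m,f^*}\big)\le\Lambda\big(\cE_m(h)+9\eps\big).
\]
By Theorem~\ref{thm:local}, with probability at least $1-\delta/3$ this candidate has excess risk at most $C\eps$.

Finally, let $\ell_f=(f(X)-Y)^2$. As $\ell_f-\ell_h=(f-h)(f+h-2Y)$, admissibility and the Cauchy-Schwarz inequality give the assumptions of Proposition~\ref{prop:select} with $b=b(L,\eta)$. Apply it to the third part of the sample, conditionally on the first two.
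\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Consider the problems $X=G$, $Y=\inr{f,X}+\xi$, where $f\in F$ and $\xi$ is an independent standard gaussian variable. The relative entropy between the samples generated by $f$ and $h$ is $N|f-h|^2/2$. Testing two points at distance $3r$ shows that $N\ge c\eps^{-1}\log(1/\delta)$, and Fano's inequality gives \eqref{eq:ent} with $k=CN\eps$.

It remains to construct a rule for the shift experiment that uses precision $CN$. Let $\dist(m,F)\le1$. We apply Proposition~\ref{prop:select} with $\ell_f=|f|^2-2\inr{m+G,f}$ and $f^*=\Pi m$, so that $\cE=\cE_m$ and $b$ is absolute. Projecting one observation $m+G$ onto the subspace $E$ of Lemma~\ref{lem:start} and then onto $F$ gives a suitable $h_0$ with probability $31/32$.

To obtain the candidates, draw independent standard gaussian variables $\xi_1,\dots,\xi_N$. With probability at least $15/16$ we have $\sum\xi_i^2/16\le N$. In that case an observation of precision $N$ can be converted into the vectors $\xi_im/4+G_i$. For $f_0\in\mathcal N$ let $v=m-f_0$, and run the given procedure on
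\[
X_i=G_i+\xi_iv/4,\qquad Y_i=\inr{f_0,X_i}+\xi_i .
\]
If $|f_0-\Pi m|\le3r$ then $|v|\le4$. These are then copies of a jointly gaussian pair, the covariance of $X$ lies between $\mathrm{Id}$ and $2\mathrm{Id}$, and the risk of $f_0+h$ is $|h|^2+(1-\inr{v,h}/4)^2$. In particular the pair is admissible. Let $h^*=\Pi m-f_0$. With probability at least $7/8$ the output $f_0+h$ satisfies
\[
|h|^2+\tfrac12\inr{v,h^*-h}\le2|h^*|^2+\eps\le19\eps,
\]
and therefore $\cE_m(f_0+h)\le|h|^2+2\inr{v,h^*-h}\le76\eps$.

With $CN$ further observations the selection step fails with probability at most $1/32$. The total failure probability is at most $1/4$, so $N_G(C\eps)\le CN$.
\end{proof}

\section{A regular gaussian rule}\label{sec:rule}

In this section and the next, $0\in F\subset\R^d$, $n\ge\max\{N_G(\eps),1/\eps\}$, and
\[
K=F\cap7rD,\qquad\Theta=\{m:|m|\le1,\ |\Pi m|\le6r\}.
\]
We are given a rule that succeeds with probability $3/4$ at precision $n$, and know nothing else about it. The first observation is that $K$ must be narrow in any $n$ directions.

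\begin{lemma}\label{lem:width}
If $\|U\|\le1$ then $\E\sup_{f\in K}\inr{UG,f}\le C\eps(\sqrt n+\|U\|_\HS)$.
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\|U\|_\HS^2\le n$. Let $\psi(x)=\max_{f\in F}(2\inr{x,f}-|f|^2)$. This function is convex and $0\le\psi(x)\le|x|^2$. Draw $m=UG/(4\sqrt n)$, set $V=\E\psi(m)$, and let $\widehat f$ be the output of the rule. Let $\bar m$ be the conditional mean of $m$ given the observation. Then
\begin{equation}\label{eq:payoff}
2\inr{m,\widehat f}-|\widehat f|^2\le\tfrac12\psi(2\bar m)+2\inr{m-\bar m,\widehat f/|\widehat f|}^2,
\end{equation}
with the convention $0/0=0$.

The covariance $S$ of $m$ satisfies $S\preceq\mathrm{Id}/(16n)$. The vector $m-\bar m$ is independent of $\widehat f$, so the last term in \eqref{eq:payoff} has mean at most $1/(8n)$. The vector $\bar m$ is gaussian with covariance $S^2(S+\mathrm{Id}/n)^{-1}\preceq S/16$, so $\E\psi(2\bar m)\le\E\psi(m/2)\le V/2$.

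The right side of \eqref{eq:payoff} is nonnegative. Given $m$ with $|m|\le1$, the left side is at least $\psi(m)-\eps$ with probability $3/4$. Hence
\[
\tfrac34\big(V-\E|m|^2 1_{\{|m|>1\}}\big)-\eps\le V/4+1/(8n).
\]
Since $\E e^{|UG|^2/4}\le e^{n/2}$ and $x1_{\{x>16n\}}\le8e^{x/4-2n}$, we have $\E|m|^21_{\{|m|>1\}}\le1/(2n)$. Therefore $V\le C\eps$. To conclude, note that $V\ge2\E\sup_{f\in K}\inr{m,f}-49\eps$.
\end{proof}

Next we pass from probability to expectation, which will allow us to average the rule.

\begin{lemma}\label{lem:expect}
There is $\phi:\R^d\to K$ such that $\E\,\cE_m(\phi(m+G/\sqrt{3n}))\le C\eps$ for every $m\in\Theta$.
\end{lemma}

\begin{proof}
Convert the observation into $y=m+G/\sqrt n$ and independent observations of precisions $4^{-j}n$, $j\ge0$. Multiplied by $2^{-j}$, the $j$-th one is an observation of $2^{-j}m$ with precision $n$. Apply the rule to it. Let $f_j$ be the output if that belongs to $K$, and let $f_j=0$ otherwise.

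The point $\Pi(\lambda m)$ maximises $2\inr{m,f}-|f|^2/\lambda$ in $F$, so its norm increases with $\lambda$. Thus $|\Pi(2^{-j}m)|\le6r$. If the $j$-th run succeeds, its output belongs to $K$, and comparing it with $\Pi m$ gives $2\inr{m,\Pi m-f_j}\le37\cdot2^j\eps$. The first successful index $j^*$ satisfies $\mathbb P(j^*\ge j)\le4^{-j}$, so $\E2^{j^*}\le2$.

Let $\widehat f$ be the $f_j$ that maximises $\inr{y,f_j}-j\eps$. Given the $f_j$, each $\inr{G,f_j}/\sqrt n$ is a centred gaussian variable with standard deviation at most $7r/\sqrt n\le7\eps$. Hence
\[
\E\inr{m,f_{j^*}-\widehat f}\le\eps\,\E j^*+\E\sup_j\big(\inr{G,f_j}/\sqrt n-j\eps\big)\le C\eps .
\]
On $K$ we have $\cE_m(f)\le2\inr{m,\Pi m-f}+49\eps$, so $\E\,\cE_m(\widehat f)\le C\eps$. Let $\phi$ be the average of $\widehat f$ over the internal randomness and use the convexity of $\cE_m$.
\end{proof}

Lemma~\ref{lem:width} involves only linear images of a gaussian vector, while the output of a rule is a nonlinear image. The following inequality, proved in Section~\ref{sec:sobolev}, connects the two.

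\begin{tcolorbox}
\begin{theorem}\label{thm:sob}
Let $g$ be a standard gaussian vector in $\R^d$ and let $\Phi:\R^d\to\R^d$ be smooth and bounded, with a bounded derivative. Let $n,B>0$. Assume that for every $\Lambda>0$ and every random matrix $U$ with $\|U\|\le\Lambda$, which may depend on $g$,
\begin{equation}\label{eq:jac}
\E\inr{U,\nabla\Phi(g)}\le B\Big(\Lambda+\sqrt{\E\|U\|_\HS^2/n}\Big).
\end{equation}
Then, for $\rho_j=2^jB/n$,
\[
\sum_{j\ge0}\rho_j\,J_{\Phi(g)}(1/\rho_j)\le CB .
\]
\end{theorem}
\end{tcolorbox}

Put $\tau=(6n)^{-1/2}$ and define the smoothed rule $\bar\phi(y)=\E\phi(y+\tau G)$, which takes values in $K$.

\begin{corollary}\label{cor:rule}
Let $B=C\eps\sqrt n$ for a suitable constant $C$, and $s_j=2^{-j}n/B$. For every $m\in\Theta$, the vector $t=\bar\phi(m+\tau g)$ satisfies
\[
\E\,\cE_m(t)\le C\eps\qquad\text{and}\qquad\sum_{j\ge0}J_t(s_j)/s_j\le CB .
\]
\end{corollary}

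\begin{proof}
The first claim follows from Lemma~\ref{lem:expect} and Jensen's inequality. For $\Phi(x)=\bar\phi(m+\tau x)$ and a fixed matrix $U$,
\[
\inr{U,\nabla\Phi(x)}=\E\inr{UG,\phi(m+\tau x+\tau G)}\le\E\sup_{f\in K}\inr{UG,f}.
\]
So Lemma~\ref{lem:width} gives \eqref{eq:jac}, and Theorem~\ref{thm:sob} applies.
\end{proof}

\section{Chaining along the output of a rule}\label{sec:chain}

We now prove Theorem~\ref{thm:local}. Let $n=\lfloor N/576\rfloor$ and $M=288n$. Only $2M$ observations are used.

\subsection{A Bayesian reformulation}

Add an independent standard gaussian vector to each observation. Its law then belongs to the set $\mathcal P$ of absolutely continuous laws with mean in $\Theta$ and with $\E\inr{Z,h}^2\le2|h|^2$ for all $h$.

A \emph{scenario} is a joint law $\Q$ of $(P,Z_1,\dots,Z_{2M})$ under which $P$ takes finitely many values in $\mathcal P$ and
\[
\kappa=\kappa(\Q)=\E\,\KL\big(\Q(\,\cdot\,|P)\,\big\|\,P^{\otimes2M}\big)<\infty .
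\]
Let $m$ be the mean of $P$. Allowing $\kappa>0$ is what will produce the optimal confidence.

\begin{proposition}\label{prop:bayes}
For every scenario there is $\Psi:(\R^d)^{2M}\to K$ such that $\E_\Q\,\cE_m(\Psi)\le C(\eps+\kappa/n)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The $K$-valued maps form a convex weak$^*$ compact subset of $L_\infty$. The function $\E_\Q\cE_m(\Psi)-C\kappa(\Q)/n$ is convex and weak$^*$ lower semicontinuous in $\Psi$. It is concave in $\Q$ by the joint convexity of relative entropy. By Fan's minimax theorem \cite{Fan}, a single $\Psi$ satisfies the conclusion of Proposition~\ref{prop:bayes} in all scenarios.

Fix $P\in\mathcal P$ and take the supremum over the scenarios in which $P$ is constant. The variational formula for relative entropy gives
\[
\log\E_{P^{\otimes2M}}\exp\big(n\cE_m(\Psi)/C\big)\le n\eps,
\]
and the claim follows from Markov's inequality.
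\end{proof}

From now on fix a scenario. Extend the sample by observations $Z_i$, $i>2M$, that given $P$ are independent with law $P$. Write $\cZ_i=(Z_1,\dots,Z_i)$. Let $P_i$ be the conditional law of $Z_{i+1}$ given $(P,\cZ_i)$ and put $\kappa_i=\E\,\KL(P_i\|P)$. By the chain rule, $\sum_i\kappa_i=\kappa$.

Let $t=\bar\phi(m+\tau g)$, where $g$ is independent of $P$ and of the sample. This is the answer of an imaginary gaussian learner, and we shall estimate it by its conditional mean. Set $J(s)=I(t;st+G\,|\,P)$. The bounds of Corollary~\ref{cor:rule} hold for $t$ and $J$, by averaging over $P$.

\subsection{Comparing the two experiments}

\begin{lemma}\label{lem:one}
Let $(O,V)$ be conditionally independent of the sample given $P$. Then
\[
\E\big|\E(m|\cZ_i,O,V)-\E(m|\cZ_i,O)\big|^2\le24\big(I(V;Z_{i+1}|\cZ_i,O)+2\kappa_i\big).
\]
\end{lemma}

\begin{proof}
Let $\mathsf h^2(p,q)=\int(\sqrt p-\sqrt q)^2$, which is jointly convex and at most $\KL(p\|q)$. If $p,q$ are mixtures of laws in $\mathcal P$, write $p-q=(\sqrt p-\sqrt q)(\sqrt p+\sqrt q)$. By the Cauchy-Schwarz inequality, the squared distance between their means is at most $8\mathsf h^2(p,q)$.

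Apply this to $p=\E(P|\cZ_i,O,V)$ and $q=\E(P|\cZ_i,O)$. Define $p',q'$ in the same way with $P_i$ in place of $P$. By convexity, $\E\mathsf h^2(p,p')$ and $\E\mathsf h^2(q,q')$ are at most $\kappa_i$. Moreover, $p'$ and $q'$ are the two conditional laws of $Z_{i+1}$, so $\E\mathsf h^2(p',q')\le I(V;Z_{i+1}|\cZ_i,O)$. Now use the triangle inequality for $\mathsf h$.
\end{proof}

The next lemma says that once half of the sample has been seen, knowing $P$ would add little information about $t$.

\begin{lemma}\label{lem:compare}
If $V=st+G$ then $I(P;V|\cZ_M)\le2J(s)+4\kappa$.
\end{lemma}

\begin{proof}
\emph{Step 1: interpolation.} Let $O_\lambda=\sqrt\lambda\,m+G'$ and $\Delta_i(\lambda)=I(P;V|\cZ_i,O_\lambda)$. Given $P$, the vector $V$ is independent of the sample and of $O_\lambda$. Therefore
\[
\Delta_i-\Delta_{i+1}=I(V;Z_{i+1}|\cZ_i,O_\lambda)\ge0
\]
and $\Delta_i(0)-\Delta_i(\lambda)=I(m;O_\lambda|\cZ_i)-I(m;O_\lambda|\cZ_i,V)$. By the I-MMSE identity and Lemma~\ref{lem:one},
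\[
-\Delta_i'=\tfrac12\E\big|\E(m|\cZ_i,O_\lambda,V)-\E(m|\cZ_i,O_\lambda)\big|^2\le12(\Delta_i-\Delta_{i+1})+24\kappa_i .
\]
We trade gaussian precision for observations at a Poisson rate. For $0\le u\le M/2$ put
\[
w_i(u)=e^{-u}u^i/i!,\qquad A(u)=\sum_{i\ge0}w_i(u)\Delta_i(12n-u/12).
\]
Then $A'=\sum_iw_i(\Delta_{i+1}-\Delta_i-\Delta_i'/12)\le2\sum_iw_i\kappa_i$. Since $\int_0^\infty w_i=1$, we get $A(M/2)\le\Delta_0(12n)+2\kappa$. A Poisson variable with mean $M/2$ is at most $M$ with probability at least $1/2$, so $\Delta_M(0)\le2A(M/2)$.

\emph{Step 2: the gaussian end.} It remains to show that $\Delta_0(12n)\le J(s)$. The observation $O_{12n}$ is a multiple of $y=m+\tau G'/\sqrt2$. Let $p(\cdot|m)$ be the density of $V$ given $m$, and let $q(\cdot|y)$ be the density of $s\bar\phi(y+\tau G''/\sqrt2)+G$ for fixed $y$. As $q(\cdot|y)$ is a probability density,
\[
\Delta_0(12n)\le\E\log\frac{p(V|m)}{q(V|y)} .
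\]
Fix $m$ and $V$, and let $\varphi$ be the conditional density of $g$ with respect to the gaussian measure. By Bayes' formula, $q(V|y)/p(V|m)=\E_{G''}\varphi((G'+G'')/\sqrt2)$. Borell's reverse hypercontractive inequality \cite{Bor}, followed by Jensen's inequality, gives
\[
\E_{G'}\log\E_{G''}\varphi\Big(\frac{G'+G''}{\sqrt2}\Big)\ge2\log\E\sqrt{\varphi(G')}\ge-\E\,\varphi(G')\log\varphi(G').
\]
The average of the last entropy over $(m,V)$ is $I(g;V|m)=J(s)$.
\end{proof}

\subsection{The chaining argument}

\begin{proof}[Proof of Proposition \ref{prop:bayes}]
Define
\[
\Psi=\frac1M\sum_{i=M}^{2M-1}\E(t|\cZ_i)\in K .
\]
Below, $\E$ includes an average over $i\in\{M,\dots,2M-1\}$. Write $\bar t=\E(t|\cZ_i)$ and $\bar m=\E(m|\cZ_i)$. By convexity and since $\E|\bar t|^2\le\E|t|^2$,
\[
\E\,\cE_m(\Psi)\le\E\,\cE_m(t)+2\E\inr{m,t-\bar t}\le C\eps+2\E\inr{m,t-\bar t}.
\]

Let $V_j=s_jt+G_j$, where the $G_j$ are coupled so that $V_{j+1}$ is obtained from $V_j/2$ by adding independent noise. Put $t_j=\E(t|\cZ_i,V_j)$, $m_j=\E(m|\cZ_i,V_j)$ and $H_j=J(s_j)+\kappa$, and note that $H_j$ decreases. The chain rule gives $\sum_{i\ge M}I(V_j;Z_{i+1}|\cZ_i)\le I(P;V_j|\cZ_M)$. Hence, by Lemmas \ref{lem:one} and \ref{lem:compare},
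\[
\E|m_j-\bar m|^2\le CH_j/n .
\]
Also, $I(t;V_j|\cZ_i)=I(P;V_j|\cZ_i)+J(s_j)\le4H_j$, and by \eqref{eq:immse},
\[
\E|t-t_j|^2\le8H_j/s_j^2 .
\]

Let $\ell\ge0$ be the first index with $s_\ell\le\sqrt n$. Since $s_0=\sqrt n/(C\eps)$ and $\eps\le4$, we have $s_\ell\ge c\sqrt n$. Write
\[
t-\bar t=(t-t_0)+\sum_{j<\ell}(t_j-t_{j+1})+(t_\ell-\bar t).
\]
For the first term, $|m|\le1$ and $J(s_0)\le CBs_0=Cn$, so
\[
\E\inr{m,t-t_0}\le C\sqrt{n+\kappa}/s_0\le C(\eps+\kappa/n).
\]
The links are martingale differences. Therefore, by the Cauchy-Schwarz inequality and Corollary~\ref{cor:rule},
\[
\sum_{j<\ell}\E\inr{m,t_j-t_{j+1}}=\sum_{j<\ell}\E\inr{m_j-\bar m,t_j-t_{j+1}}\le\frac C{\sqrt n}\sum_{j<\ell}\frac{H_j}{s_j}\le C\Big(\eps+\frac\kappa n\Big).
\]
Finally, $|t|\le7r$, so $J(s_\ell)\le Cn\eps$ by \eqref{eq:immse}, and
\[
\E\inr{m,t_\ell-\bar t}=\E\inr{m_\ell-\bar m,t_\ell-\bar t}\le Cr\sqrt{H_\ell/n}\le C(\eps+\kappa/n).\qedhere
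\]
\end{proof}

\section{Proof of Theorem \ref{thm:sob}}\label{sec:sobolev}

Let $p=\Phi(g)$, which we may assume is not constant. Write $J=J_p$ and $\cW=\sum_{j\ge0}\rho_jJ(1/\rho_j)$. By \eqref{eq:immse}, $\cW$ is finite.

Through integration by parts, \eqref{eq:jac} limits the correlation between a Lipschitz function of $p$ and the gaussian input. We show that a large $\cW$ would produce a Lipschitz function that violates this limit. There are three ingredients: splitting $p$ into scales, finding a correlated function at each scale, and gluing those functions without adding up their Lipschitz constants.

We repeatedly use Kirszbraun's theorem: a Lipschitz map defined on a subset of a Euclidean space, with values in a Euclidean space, extends with the same constant.

\subsection{Splitting into scales}

\begin{lemma}\label{lem:split}
There are maps $v_0,\dots,v_{j_1}:\R^d\to\R^d$ such that
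\[
\sum_j|v_j(x)-v_j(x')|^2\le|x-x'|^2\qquad\text{for all }x,x',
\]
each $z_j=v_j(p)/\rho_j$ is subgaussian, and $\cW\le C\sum_j\rho_je_j$, where $e_j=\E|z_j|^2$.
\end{lemma}

\begin{proof}
Let $\cS$ be the set of subgaussian $\R^d$-valued functions of $g$. It is closed and convex in $L_2$ and stable under conditional expectations, and membership in it depends only on the law.

\emph{Step 1.} We claim that the $L_2$ projection of a bounded $q$ onto $\rho\cS$ has the form $v(q)$, for a map $v$ that satisfies
\begin{equation}\label{eq:firm}
|v(x)-v(x')|^2+|(x-v(x))-(x'-v(x'))|^2\le|x-x'|^2 .
\end{equation}
(For projections in the convex order, the analogous fact is due to Gozlan and Juillet \cite{GJ}.) Suppose first that $q$ is constant on finitely many cells of equal probability. Then so is its projection, and exchanging the values of $q$ on two cells exchanges the values of the projection. A projection onto a convex set satisfies \eqref{eq:firm} in the $L_2$ norm. Applied to $q$ and its exchanged version, this gives \eqref{eq:firm} for the two values. Now \eqref{eq:firm} means that $2v-\mathrm{id}$ is $1$-Lipschitz, so $v$ extends to $\R^d$. The general case follows by $L_2$ approximation and the Arzel\`a-Ascoli theorem.

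\emph{Step 2.} Let $p_0=p-\E p$, let $\rho_jz_j$ be the projection of $p_j$ onto $\rho_j\cS$, and put $p_{j+1}=p_j-\rho_jz_j$. Iterating \eqref{eq:firm} gives the maps $v_j$, and shows that each $p_j$ is a centred $1$-Lipschitz function of $p$. By Hoeffding's lemma, $p_{j+1}=0$ once $\rho_j$ exceeds the diameter of the range of $\Phi$.

Let $W(q)=\sup_{z\in\cS}\E\inr{z,q}$. By the characterisation of the projection,
\[
W(p_{j+1})=\E\inr{z_j,p_{j+1}}\le\rho_{j+1}\sqrt{e_je_{j+1}}+W(p_{j+2}).
\]
Summing, $W(p_1)\le C\sum_j\rho_je_j$.

\emph{Step 3.} We claim that
\begin{equation}\label{eq:area}
\int_0^\infty J_{p_1}(s)\frac{ds}{s^2}=\int_0^\infty\mathrm{mmse}(p_1|sp_1+G)\,ds\le2W(p_1).
\end{equation}
The equality follows from the I-MMSE identity. The inequality is a form of the majorizing measures theorem \cite{Liu}, and we adapt Zadik's argument \cite{Zad}. For a continuous function $\chi$ on the support of $p_1$, let
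\[
A(s)=\E\max_x\Big(\inr{G,x-p_1}-\frac s2|x-p_1|^2-\chi(x)+\chi(p_1)\Big)\ge0,
\]
with the maximum taken over that support. A maximiser $\widehat x$ is a function of $sp_1+G$. Thus $-A'(s)=\frac12\E|\widehat x-p_1|^2\ge\frac12\mathrm{mmse}(p_1|sp_1+G)$ for almost every $s$, and the integral is at most $2A(0)$. By Kantorovich duality, $\inf_\chi A(0)$ is the supremum of $\E\inr{G,p_1}$ over all couplings of $G$ and $p_1$. In any coupling $\E(G|p_1)\in\cS$, which proves \eqref{eq:area}.

Finally, $sp_0+G$ can be formed from $\sqrt2sp_1+G'$ and $\sqrt2s\rho_0z_0+G''$. Hence $J(s)\le J_{p_1}(\sqrt2s)+s^2\rho_0^2e_0$. Summing over $s=1/\rho_j$ and using \eqref{eq:area} gives $\cW\le CW(p_1)+2\rho_0e_0$.
\end{proof}

\subsection{A single scale}

\begin{lemma}\label{lem:single}
Let $g=(a+2g')/\sqrt5$, where $a,g'$ are independent standard gaussian vectors in $\R^d$. Let $Q$ be a bounded function of $g$ with values in a Euclidean space, $V=Q+G$ and $\theta\in(0,1)$. There is a map $u(y,a)\in\R^d$ that is $\theta^{-1/2}$-Lipschitz in $y$, such that $u=u(V,a)$ is square integrable and
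\[
I(V;a)+\E|u|^2\le3\E\inr{u,g'}+3\theta\,\E|Q|^2 .
\]
\end{lemma}

\begin{proof}
Let $f(y,a)=\log\E_{g'}\exp(\inr{y,Q}-|Q|^2/2)$. Given $a$, the density of $g$ is proportional to $\exp(-|\sqrt5g-a|^2/8)$. It follows that $f(y,a)+|a|^2/8$ is a log-Laplace transform, hence jointly convex, and that
\[
\nabla f(V,a)=(\bar Q,\bar g/2),\qquad\bar Q=\E(Q|V,a),\quad\bar g=\E(g'|V,a).
\]
Define $(w,u)$ as the unique maximiser in
\[
\Upsilon(y,a)=\max_{w,u}\Big(f(y,a)-f(y-w,a-u)-\frac{|w|^2}{2\theta}-\frac{|u|^2}2\Big).
\]
Then $\nabla f(y-w,a-u)=(w/\theta,u)$. For two points $y,y'$ and the same $a$, monotonicity of the gradient of a convex function gives
\[
\tfrac34|u-u'|^2\le\theta^{-1}\inr{w-w',(y-y')-(w-w')}\le|y-y'|^2/(4\theta).
\]
This proves the Lipschitz bound. By convexity again,
\begin{equation}\label{eq:up}
0\le\Upsilon(V,a)\le\tfrac\theta2|\bar Q|^2+\tfrac12\inr{u,\bar g}-\tfrac38|u|^2,
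\end{equation}
and in particular $u$ is square integrable.

Given $V=y$, the density of $a$ with respect to the gaussian measure is proportional to $e^{f(y,\cdot)}$. Let $h_y$ be its relative entropy, so that $\E h_V=I(V;a)$. By Talagrand's transportation inequality \cite{Tal}, this conditional law can be coupled with a standard gaussian $\tilde a$ so that $\E|a-\tilde a|^2\le2h_y$. By Jensen's inequality, $\E(f(y,a)-f(y,\tilde a))\ge h_y$. The choice $w=0$, $u=(a-\tilde a)/2$ and midpoint convexity give
\[
\Upsilon(y,a)\ge\tfrac12\big(f(y,a)-f(y,\tilde a)\big)-\big(\tfrac1{32}+\tfrac18\big)|a-\tilde a|^2 .
\]
Hence $\E\Upsilon(V,a)\ge\frac3{16}I(V;a)$. Combine this with \eqref{eq:up} and $\E\inr{u,\bar g}=\E\inr{u,g'}$.
\end{proof}

\subsection{Gluing the scales}

\begin{lemma}\label{lem:glue}
For $j_0\le j\le j_1$ let $k_j\ge1$ and $d_j\le Ck_j$, and let $T_j:\R^{d_j}\to\R^d$ be $1$-Lipschitz with $T_j(0)=0$. For every $\Lambda\ge4$ there is a $2\Lambda$-Lipschitz map $\Xi$ on the Euclidean sum of the spaces $\R^{d_j}$ such that
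\[
\E\sup_q\Big\langle\sum_jT_j(q_j)-\Xi(q),G\Big\rangle\le\frac C\Lambda\sum_j\rho_jk_j .
\]
The supremum is over all $q=(q_j)$ with $|q_j|\le3\rho_j\sqrt{k_j}$.
\end{lemma}

\begin{proof}
We first describe how to add one map $T=T_j$ to a given vector $b\in\R^d$. Consider the finite convex function
\[
h(x,b)=\max_{\zeta\in\R^{d_j}}\big(\Lambda\inr{x,\zeta}-\inr{b,T(\zeta)}-\Lambda^2|\zeta|^2/2\big).
\]
For $q\in\R^{d_j}$, let $(\Lambda x,b')$ be the image of $(2\Lambda q,b)$ under the proximal map $(\mathrm{id}+\partial h)^{-1}$. That map is a contraction, so $b'$ is a $1$-Lipschitz function of $(2\Lambda q,b)$.

By the formula for the subdifferential of a maximum, there is a probability measure $\nu$ on the maximisers in $h(\Lambda x,b')$ such that
\[
2q=x+\int\zeta\,d\nu,\qquad b'=b+\int T(\zeta)\,d\nu .
\]
A maximiser minimises $\Lambda^2|\zeta-x|^2/2+\inr{b',T(\zeta)}$. Comparing it with $\zeta=x$ shows that $|\zeta-x|\le2|b'|/\Lambda^2$. Hence $|q-x|\le|b'|/\Lambda^2$ and
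\begin{equation}\label{eq:active}
|\zeta-q|\le3|b'|/\Lambda^2\qquad\text{on the support of }\nu .
\end{equation}
In particular $|b'|\le|b|+|q|+3|b'|/16$, so $|b'|\le\frac54(|b|+|q|)$.

Start with $b_{j_0-1}=0$, obtain $b_j$ from $(q_j,b_{j-1})$ in this way, and set $\Xi(q)=b_{j_1}$. By induction $\Xi$ is $2\Lambda$-Lipschitz. For $q$ as in the statement,
\[
|b_j|\le R_j:=3\sum_{i\le j}(5/4)^{j-i+1}\rho_i\sqrt{k_i}.
\]
By \eqref{eq:active}, $T_j(q_j)-(b_j-b_{j-1})$ belongs to the convex hull of
\[
\big\{T_j(q)-T_j(\zeta):|q|\le R_j,\ |\zeta-q|\le3R_j/\Lambda^2\big\}.
\]
This set has radius at most $3R_j/\Lambda^2$, and its entropy at scale $u\le R_j$ is at most $Ck_j\log(CR_j/u)$. By Dudley's inequality its gaussian width is at most $CR_j\sqrt{k_j}/\Lambda$. Finally, since $5/4<\sqrt2$,
\[
\sum_jR_j\sqrt{k_j}\le C\sum_{i\le j}\Big(\frac5{4\sqrt2}\Big)^{j-i}\sqrt{\rho_ik_i}\sqrt{\rho_jk_j}\le C\sum_j\rho_jk_j.\qedhere
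\]
\end{proof}

\subsection{Completing the proof}

We reveal $g$ gradually. Let $\beta=2/\sqrt5$, let $a_0,a_1,\dots$ be independent standard gaussian vectors, and set $g_\ell=5^{-1/2}\sum_{i\ge\ell}\beta^{i-\ell}a_i$. We may take $g=g_0$, and $g_\ell=(a_\ell+2g_{\ell+1})/\sqrt5$. If $Q$ is a bounded function of $g$ and $V=Q+G$, then
\[
I(Q;V)=\sum_{\ell\ge0}I(V;a_\ell|a_{<\ell}).
\]
Apply Lemma~\ref{lem:single} to $g_\ell$, conditionally on $a_{<\ell}$, with the parameter $\theta_\ell=\theta/(\ell+1)^2$. We obtain a $\theta_\ell^{-1/2}$-Lipschitz map $u_\ell$, depending on $a_{\le\ell}$, for which
\begin{equation}\label{eq:stage}
I(V;a_\ell|a_{<\ell})+\E|u_\ell(V)|^2\le3\E\inr{u_\ell(V),g_{\ell+1}}+3\theta_\ell\E|Q|^2 .
\end{equation}

Next, let $T:\R^d\to\R^d$ be a random $\Lambda$-Lipschitz map such that $(T,a_{\le\ell})$ is independent of $g_{\ell+1}$. Suppose that $\|\nabla T\|_\HS^2\le h$ almost everywhere, for a continuous random function $h$. If $T$ is smooth, gaussian integration by parts gives $\E\inr{T(p),g_{\ell+1}}=\beta^{\ell+1}\E\,\mathrm{tr}(\nabla T(p)\nabla\Phi(g))$. So by \eqref{eq:jac}, and by mollification in general,
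\begin{equation}\label{eq:stein}
\E\inr{T(p),g_{\ell+1}}\le\beta^\ell B\Big(\Lambda+\sqrt{\E h(p)/n}\Big).
\end{equation}

\emph{Step 1: each scale satisfies $\rho_je_j\le CB$.} Take $Q=z_j$ in \eqref{eq:stage} and $T(x)=\E_Gu_\ell(v_j(x)/\rho_j+G)$. By Bessel's inequality, \eqref{eq:stein} applies with $h(x)=\rho_j^{-2}\E_G|u_\ell(v_j(x)/\rho_j+G)|^2$. Thus
\[
\E\inr{u_\ell(V),g_{\ell+1}}\le\frac{\beta^\ell B}{\rho_j}\Big(\theta_\ell^{-1/2}+\sqrt{\E|u_\ell(V)|^2/n}\Big).
\]
Absorb the square root in the left side of \eqref{eq:stage}, use that $B/(\rho_jn)\le1$, and sum over $\ell$. This gives
\[
I(z_j;V)\le C\theta^{-1/2}B/\rho_j+5\theta e_j .
\]
On the other hand, by \eqref{eq:immse} and \eqref{eq:DV}, $e_j=\mathrm{mmse}(z_j|V)+\E|\E(z_j|V)|^2\le4I(z_j;V)$. The choice $\theta=1/40$ proves the claim.

\emph{Step 2: dimension reduction.} Let $A=2^{j_0}$ be a large absolute constant, to be chosen. For $j_0\le j\le j_1$ put $k_j=J(A/\rho_j)>0$, so that
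\[
S:=\sum_{j=j_0}^{j_1}\rho_jk_j\le A\cW .
\]
Let $\widehat z_j=\E(z_j|Ap/\rho_j+G)$. Then $I(z_j;\widehat z_j)\le k_j$. As $v_j$ is $1$-Lipschitz, \eqref{eq:immse} gives $\E|z_j-\widehat z_j|^2\le2k_j/A^2$, and with \eqref{eq:DV} it follows that $e_j\le4k_j$.

We now pass to independent copies, in the spirit of \cite{Liu}. Replace $\Phi$ and each $v_j$ by the direct sum of $R$ copies. Then $\cW,S,e_j,k_j$ are multiplied by $R$ and the conclusions of Lemma~\ref{lem:split} persist. Considering the diagonal blocks of $U$ shows that \eqref{eq:jac} holds with $Rn$ and $RB$. Hence the $\rho_j$, and the inequality we wish to prove, are unchanged.

Shannon's rate-distortion theorem \cite{Ber} states that for a bounded pair $(z,\widehat z)$, a vector of $R$ independent copies of $z$ is approximated by a set of $\exp(RI(z;\widehat z)+o(R))$ points with mean squared error at most $R\,\E|z-\widehat z|^2+o(R)$. Taking $R$ large and keeping the same notation, we may therefore assume that $k_j\ge1$ and that there are sets $\mathcal C_j$ with
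\[
0\in\mathcal C_j\subset3\sqrt{k_j}D,\qquad\log|\mathcal C_j|\le2k_j,\qquad\E\,\dist^2(z_j,\mathcal C_j)\le3k_j/A^2 .
\]
Projecting the sets onto the ball has a negligible cost, by the law of large numbers and since $e_j\le4k_j$.

By the Johnson-Lindenstrauss lemma and Kirszbraun's theorem, there is a $1$-Lipschitz map $\Gamma_j$ into the ball of radius $3\sqrt{k_j}$ in $\R^{d_j}$, $d_j\le Ck_j$, that shrinks distances in $\mathcal C_j$ by at most a factor of $2$. Let $Q_j=\Gamma_j(z_j)$, $V_j=Q_j+G_j$ and $I_j=I(Q_j;V_j)$. A $2$-Lipschitz extension of the inverse of $\Gamma_j|_{\mathcal C_j}$ maps $Q_j$ to a point within $3\,\dist(z_j,\mathcal C_j)$ of $z_j$. Hence, by \eqref{eq:immse},
\[
\mathrm{mmse}(z_j|V_j)\le8\,\mathrm{mmse}(Q_j|V_j)+54k_j/A^2\le16I_j+54k_j/A^2,
\]
and by \eqref{eq:DV}, $e_j\le18I_j+54k_j/A^2$. Lemma~\ref{lem:split} and Step 1 now give
\[
\cW\le Cj_0B+C\sum_{j=j_0}^{j_1}\rho_jI_j+C\cW/A .
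\]
Fix $A$ so that the last term is at most $\cW/2$. Then
\begin{equation}\label{eq:reduced}
\cW\le CB+C\sum_{j=j_0}^{j_1}\rho_jI_j\qquad\text{and}\qquad S\le C\cW .
\end{equation}

\emph{Step 3: all scales at once.} Fix $\ell$. Let $u_{\ell,j}$ be the map in \eqref{eq:stage} for $Q=Q_j$, and set
\[
q_j(x)=\rho_j\Gamma_j(v_j(x)/\rho_j),\qquad T_j(q)=\theta_\ell^{1/2}\rho_j\big(u_{\ell,j}(q/\rho_j+G_j)-u_{\ell,j}(G_j)\big).
\]
The maps $T_j$ are $1$-Lipschitz, vanish at $0$, and depend only on $a_{\le\ell}$ and $G_j$. Let $\Xi$ be given by Lemma~\ref{lem:glue} with $\Lambda=4\theta_\ell^{-3/2}$, and let $T(x)=\Xi((q_j(x))_j)$.

By Lemma~\ref{lem:split}, $T$ is $2\Lambda$-Lipschitz. It factors through a space of dimension $\sum d_j\le CS/\rho_0=CSn/B$, and that bounds the rank of its derivative. So \eqref{eq:stein} applies with $h=C\Lambda^2Sn/B$. Together with Lemma~\ref{lem:glue}, applied to the gaussian vector $g_{\ell+1}$, this gives
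\[
\E\Big\langle\sum_jT_j(q_j(p)),g_{\ell+1}\Big\rangle\le C\beta^\ell\Lambda\big(B+\sqrt{BS}\big)+CS/\Lambda .
\]
The left side equals $\theta_\ell^{1/2}\sum_j\rho_j\E\inr{u_{\ell,j}(V_j),g_{\ell+1}}$. Since $|Q_j|^2\le9k_j$, \eqref{eq:stage} yields
\[
\sum_j\rho_jI(V_j;a_\ell|a_{<\ell})\le C\beta^\ell\theta_\ell^{-2}\big(B+\sqrt{BS}\big)+C\theta_\ell S .
\]
Sum over $\ell$ and use \eqref{eq:reduced} to obtain
\[
\cW\le C\theta^{-2}\big(B+\sqrt{B\cW}\big)+C\theta\cW .
\]
Let $\theta$ be a small absolute constant. As $\cW$ is finite, it follows that $\cW\le CB$. \qed

\section{Additional remarks}

\subsection{Comparison to previous work}

The closest result is that of Bartl and Mendelson \cite{BM}. Apart from requiring compactness and an upper bound on the noise level, Theorem~\ref{thm:main}(1) uses their assumptions, and by \eqref{eq:LSE} below it implies \eqref{eq:BM}. The characterisations by local entropy in \cite{Men,Ney,LiN} concern well-specified models. That misspecification can change the rate for large classes was shown by Rakhlin, Sridharan and Tsybakov \cite{RST}.

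Comparing regression with a gaussian shift is the subject of asymptotic equivalence theory \cite{BL}. That theory gives much more than a comparison of one risk up to constants, but it needs smoothness and fails for large classes \cite{BZ}. The transfer is not automatic for finite samples either: for unrestricted means and $\ell_p$ losses, heavy tails do change the minimax rate \cite{AC}.

Several ideas in the proof have earlier sources. Lower bounds by the gaussian width, as in Lemma~\ref{lem:width}, appear for mean estimation in \cite{DL}. Bounding a posterior covariance by an information gain is the method of Russo and Van Roy \cite{RV}, and chaining with mutual information was introduced in \cite{AAV}. The debts of Section~\ref{sec:sobolev} to \cite{GJ,Liu,Zad} are indicated there. The selection step is a multiscale testing argument in the tradition of Le Cam and Birg\'e, with median-of-means tests as in \cite{LM}; see also \cite{Ney,LiN}.

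\subsection{The gaussian experiment vs the gaussian fixed points}\label{sec:examples}

Let $w(r)=\sup_{f\in F}\E\sup_{h\in(F-f)\cap rD}\inr{G,h}$. Then
\begin{equation}\label{eq:LSE}
N_G(\eps)\le1+\frac{C\sigma^2w(r)^2}{\eps^2}\quad\text{and}\quad\frac{\sigma^2w(r)^2}{\eps^2}\le C\max\Big\{N_G(\eps),\frac{\sigma^2}\eps,\dim H\Big\}.
\end{equation}
For the first inequality, the least squares rule satisfies $|\widehat f-\Pi m|^2\le\cE_m(\widehat f)\le2\sigma n^{-1/2}\inr{G,\widehat f-\Pi m}$. By convexity and Markov's inequality, it succeeds once $8\sigma w(r)<\eps\sqrt n$. The second inequality is Lemma~\ref{lem:width} with $U=\mathrm{Id}$. So the gaussian width is sharp when the sample size exceeds the dimension. In general it is not.

\begin{example}
Let $\sigma=1$ and let $F\subset\ell_2$ be the ellipsoid with semi-axes $i^{-\alpha}$, where $0<\alpha<1/2$. The bound \eqref{eq:BM} is infinite, while \eqref{eq:Fano} is of order $\eps^{-1-1/(2\alpha)}$ for fixed $\delta$. For small $\eps$, $N_G(\eps)$ is of order $\eps^{-1/\alpha}$, with constants depending on $\alpha$. This is the exponent found in \cite{RST}.

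For the upper estimate, keep the first $(C/\eps)^{1/\alpha}$ coordinates and use \eqref{eq:LSE}. For the lower one, the proof of Lemma~\ref{lem:width} applies to the projection onto the first $n=\lceil\max\{N_G(\eps),1/\eps\}\rceil$ coordinates and gives $\min\{n^{-\alpha},r\}\le C\eps$.
\end{example}

In that example the width fails because of scales whose entropy exceeds the sample size. The next one shows that removing those scales is not enough.

\begin{example}
Let $T$ be a large integer, $\gamma=T^{-2}$, $A=\lceil CT^4\rceil$, $n_s=A^s$ and $n=2n_T$. Build a tree of depth $T$ as follows. Each vertex $\nu$ at depth $s-1$ owns $n_s$ private coordinates, with coordinate projection $P_\nu$. The edges to its children are labelled by the vectors $\{\pm1/n_s\}^{n_s}$ in those coordinates. Let $t_\nu$ be the sum of the labels on the path to $\nu$, let $F=\mathrm{conv}\{t_\nu\}$ and take $\sigma^2=n$.

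There are at most $e^n$ vertices and $|t_\nu|^2\le2/A$. Choosing children greedily shows that $\E\max_\nu\inr{G,t_\nu}\ge T\sqrt{2/\pi}$. So for constant accuracy, the gaussian width of these $e^n$ points asks for a sample of order $T^2n$, and $T$ is of order $\log n/\log\log n$. Nevertheless, $N_G(17)\le2n$.

Indeed, sample size $2n$ provides $y=m+G$ and $y'=m+G'$, and $|m|^2\le2n$. There are at most $e^{2n_{s-1}}$ vertices at depth $s-1$. By the union bound, with probability $9/10$ all of them satisfy, for every $s$,
\[
\big||P_\nu G|^2-n_s\big|\le\gamma n_s,\qquad|\inr{P_\nu m,G}|\le\sqrt{\gamma n_s}\,|P_\nu m| .
\]
Call $\nu$ \emph{active} if $|P_\nu y|^2\ge(1+4\gamma)n_s$. An active vertex has $|P_\nu m|^2\ge\gamma n_s\ge1$, so there are at most $2n$ of them. An inactive one has $|P_\nu m|\le4\sqrt{\gamma n_s}$, so an edge leaving it contributes at most $4/T$ to $\inr{m,\cdot}$.

Take as candidates $0$ and the points $t_\nu+\mathrm{sign}(P_\nu y)/n_s$ for active $\nu$. Using the signs of $y$ instead of those of $m$ costs at most $2\|P_\nu G\|_1/n_s\le3$. By considering the last active vertex on an optimal path, some candidate maximises $\inr{m,\cdot}$ over $F$ up to an error of $7$. Choosing a candidate by means of $y'$ costs at most $C\sqrt{(\log n)/A}\le1$ with probability $9/10$. Hence $\cE_m(\widehat f)\le17$.

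This rule uses quadratic statistics to decide which parts of $F$ matter. Theorem~\ref{thm:main} shows that its advantage survives for every admissible pair.
\end{example}

\subsection{What the theorem does not say}

The number $N_G$ is a minimax value, and we do not have a closed geometric formula for it in general. The lower bound concerns the hardest problems with a given crude $L_2$ structure, and does not exclude that a particular design is easier. For $\eps>\sigma^2$ the upper bound applies with $\sqrt\eps$ in place of $\sigma$, but we claim no converse in that range. Finally, the procedure comes from a minimax theorem and is not computationally feasible.

\appendix
\section{Proofs for the selection procedure}\label{app}

By convexity, \eqref{eq:ent} remains true when $3r$ is replaced by any $u\ge3r$ and $6r$ by $2u$. Iterating, for $f\in F$, $u\ge3r$ and $A\ge1$,
\begin{equation}\label{eq:doubling}
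\log\mathcal M\big(F\cap(f+AuD),uD\big)\le Ck\log(2A).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:start}]
Let $j=\lceil2k\rceil$, and let $\omega_i$ be $i!$ times the maximal volume of an $i$-dimensional simplex in $F$. If $\omega_{j+1}=0$, let $E$ be the affine hull of $F$. Otherwise let $E$ be spanned by a maximal $j$-simplex. Then $F$ lies within distance $h=\omega_{j+1}/\omega_j$ of $E$. All the heights of a maximal $(j+1)$-simplex are at least $h$, so it contains a ball of dimension $j+1$ and radius $h/(j+2)$. If that radius were at least $6r$, a volume comparison would give $2^{j+1}>e^k$ points contradicting \eqref{eq:ent}. Thus $h\le Ck$.

Now consider an admissible pair and let $\gamma=1/(8L^4)$. By the Paley-Zygmund inequality, $\mathbb P(|v(X)|\ge\|v\|_{L_2}/2)\ge4\gamma$ for $v\in E-E$. These events form a class of VC dimension at most $Ck$. So with probability at least $1-e^{-cN}$, each of them contains at least $3\gamma N$ sample points.

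Let $f_E$ be the point of $E$ nearest to $f^*$, so that $\|f_E-Y\|_{L_2}\le Ck$. By the Chebyshev and Hoeffding inequalities, with probability at least $1-e^{-cN}$ we have $|f_E(X_i)-Y_i|\le C'k$ for all but $\gamma N$ indices. Select any $f\in E$ with this property. On both events $\|f-f_E\|_{L_2}\le4C'k$, and $h_0=\Pi f$ is as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:select}]
Discard the candidates with $|\tilde f-f|>(b+3)r$. The good candidate is within $br$ of $f^*$ and survives. Consider the scales $u=3r2^j$, $j\ge0$, up to the first one that is at least $k$. If $u\le6$, let $S_u$ be the set of remaining candidates. Otherwise let $S_u$ be a maximal $u$-separated subset of $F$. In both cases $S_u$ contains a point $f_u$ with $\cE(f_u)\le2bu^2$, and hence with $|f_u-f^*|\le2bu$.

Let $S_u'=S_u\cap(f^*+10buD)$. By \eqref{eq:doubling}, $\log|S_u'|\le Ck\min\{u^2,1\}/\eps$. For $f,h\in S_u'$ the variance of $\ell_f-\ell_h$ is at most $C(1+u^2)u^2$.

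Recall that for $1\le x\le cN$, the median-of-means estimates the mean of a variable with variance $v$ up to $C\sqrt{vx/N}$, with probability at least $1-e^{-x}$. Take $x=2cN\min\{u^2,1\}$ with $c$ small. By the union bound, with probability at least $1-\exp(-cN\min\{u^2,1\})$, all the differences $\cE(f)-\cE(h)$ for $f,h\in S_u'$ are estimated up to $u^2$. There are at most $C\log(2k)$ scales above $1$, so this holds at all scales with probability at least $1-2e^{-c'N\eps}$.

Start from $h_0$ at the largest scale and descend. Suppose that at scale $u$ the current point $h$ satisfies $|h-f^*|\le4bu$, as is the case initially. The list $S_u\cap(h+6buD)$ contains $f_u$ and is contained in $S_u'$. Fix one of its members, and move to the member $h'$ whose estimated difference from it is smallest. Then $\cE(h')\le2bu^2+2u^2\le4bu^2$, so $|h'-f^*|\le4b(u/2)$ and the induction continues. At the last scale, $\cE(h')\le36b\eps$.
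\end{proof}

\end{document}
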